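\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hyp}[theorem]{Hypothesis}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\T}{\mathbb T}
\newcommand{\I}{\mathcal I}
\newcommand{\N}{\mathcal N}
\newcommand{\an}{\mathrm{an}}
\newcommand{\et}{\text{\'et}}
\newcommand{\Syl}{\mathrm{Syl}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Hom}{\mathrm{Hom}}

\begin{document}

\title{The Quillen complex of a coprime extension is Cohen--Macaulay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an elementary abelian $p$-group of rank $r$ acting on a finite $p'$-group $K$. We prove that the complex of non-trivial $p$-subgroups of $K\rtimes A$ is Cohen--Macaulay, with no restriction on $p$, on $r$ or on the composition factors of $K$. This solves a problem posed by Quillen in 1978. The vanishing of homology is proved without the classification of the finite simple groups, by studying one family of covers of the projective line both over the complex numbers and $p$-adically. As applications, we determine the effect of $O_{p'}(G)$ on the $p$-subgroup complex of an arbitrary finite group $G$, and we give a classification-free proof of Quillen's conjecture for $p$-soluble groups.
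\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with how far a finite group is determined by its $p$-local subgroups. In \cite{PS}, Parker and Stroth recognise $\mathrm{McL}$ and its automorphism group from two $3$-local subgroups. On the way they have to exclude strongly $3$-embedded subgroups in certain sections, and normal $3'$-subgroups in certain centralizers. Obstacles of these two kinds recur throughout local analysis, and both can be studied in one space.

For a finite group $G$, let $\Delta(G)$ be the order complex of the poset of non-trivial elementary abelian $p$-subgroups of $G$. This is the \emph{Quillen complex} of $G$. When $p$ divides $|G|$, it is connected if and only if $G$ has no strongly $p$-embedded subgroup \cite[Proposition 5.2]{Q}. If it is simply connected, then $G$ can be reconstructed from $p$-local data, as the fundamental group of the complex of groups formed by the stabilizers of simplices. The higher homotopy groups of $\Delta(G)$ are the further obstructions to recovering the classifying space of $G$ from the same data. To know what a normal $p'$-subgroup contributes to these obstructions, one has to understand extensions of a $p'$-group by an elementary abelian $p$-group.

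A complex is \emph{$d$-spherical} if it is $d$-dimensional and $(d-1)$-connected. It is \emph{Cohen--Macaulay of dimension $d$} if, in addition, the link of each $k$-simplex is $(d-k-1)$-spherical. Our main theorem is the following.

\begin{theorem}\label{main}
Suppose that $A$ is an elementary abelian $p$-group of rank $r\ge1$ which acts on a finite $p'$-group $K$. Then $\Delta(K\rtimes A)$ is Cohen--Macaulay of dimension $r-1$. In particular, it is homotopy equivalent to a wedge of spheres of dimension $r-1$.
\end{theorem}

Quillen proved this for soluble $K$ \cite[Theorem 11.2]{Q} and asked whether solubility can be dropped \cite[Problem 12.3]{Q}. For $r=2$ the theorem is the familiar statement that $K=\langle C_K(a)\mid a\in A^\#\rangle$. For $r=3$ it says that $K$ is the universal completion of the amalgam of these centralizers, and so it contains a conjecture of Aschbacher \cite{A}. Aschbacher verified his conjecture when the composition factors of $K$ are alternating groups, Mathieu groups, groups $\mathrm L_2(2^n)$ or groups of Lie rank at least $2$, and Segev \cite{Seg} treated many groups of Lie rank $1$. See \cite{MP} for an account of this work. It deals with the fundamental group, one family of simple groups at a time. Our main contribution is an argument which deals with homology in all degrees and does not look at the composition factors of $K$.

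Theorem~\ref{main} has consequences for all finite groups. We write $m(E)$ for the rank of $E$, and $\Delta(G)_{>E}$ for the subcomplex spanned by the subgroups which properly contain $E$.

\begin{corollary}\label{general}
Suppose that $N$ is a normal $p'$-subgroup of a finite group $G$. For a vertex $E$ of $\Delta(G/N)$, let $N_E$ be its preimage in $G$. The following hold.
\begin{enumerate}
\item If $\Delta(G/N)$ is connected, then
$$\Delta(G)\simeq\Delta(G/N)\vee\bigvee_E\ \Delta(N_E)*\Delta(G/N)_{>E},$$
and $\Delta(N_E)$ is a wedge of spheres of dimension $m(E)-1$ up to homotopy.
\item Let $k\ge0$. If $\Delta(G/N)$ is $k$-connected and each $\Delta(G/N)_{>E}$ is $(k-m(E))$-connected, then $\Delta(G)$ is $k$-connected.
\item If $\Delta(G/N)$ is Cohen--Macaulay, then so is $\Delta(G)$.
\end{enumerate}
\end{corollary}

For soluble $N$, part (i) is due to Pulkus and Welker \cite{PW}. Its consequences for the fundamental group were obtained in \cite{A,MP} subject to Aschbacher's conjecture.

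The proof of Theorem~\ref{main} rests on the next result, which is proved without the classification of the finite simple groups.

\begin{theorem}\label{homology}
Suppose that $K$, $A$ and $r$ are as in Theorem~\ref{main}. Then
\begin{enumerate}
\item $\widetilde H_i(\Delta(K\rtimes A);\Z)=0$ for $i\ne r-1$; and
\item $\widetilde H_{r-1}(\Delta(K\rtimes A);\Z)$ is free abelian, and is non-zero if and only if $A$ acts faithfully on $K$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{qc}
If $G$ is $p$-soluble of $p$-rank $r\ge1$ and $O_p(G)=1$, then $\widetilde H_{r-1}(\Delta(G);\mathbb Q)\ne0$.
\end{corollary}

Corollary~\ref{qc} is the strong form of Quillen's conjecture for $p$-soluble groups. The statement is known, but the published proofs use the classification; see \cite{AS,DR}. D\'\i az Ramos \cite{DR} avoids the classification when every prime divisor of $|O_{p'}(G)|$ exceeds $r$. Our proof avoids it altogether. A proof of Quillen's conjecture for all finite groups has recently been announced in \cite{OAI}. That conjecture asserts that some homology group is non-zero, whereas Theorem~\ref{main} asserts that the lower ones vanish, and we make no use of it.

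We now describe the proof of Theorem~\ref{homology}~(i). Put $G=K\rtimes A$. The subsets of $G$ whose images in $A$ are linearly independent form a complex $\I$, which is $(r-2)$-connected for trivial reasons. There is a map $\Delta(G)\to\I$, and we would like a map back. This amounts to choosing, coherently, a non-trivial $p$-subgroup for each weighted set of elements $z_j$ which need not commute. To do so, we cut the Riemann sphere along consecutive intervals, whose lengths are the weights, and glue $|G|$ sheets across the $j$th interval according to $z_j$. The resulting covers lie in an algebraic family. We then replace the usual absolute value by a $p$-adic one. On a disc of suitable radius about $\infty$, the monodromy group of each cover turns out to be a non-trivial $p$-group. The two topologies on the parameter space are unrelated, but \'etale cohomology compares them, and this is enough to split the map $\Delta(G)\to\I$ in cohomology.

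Extracting $p$-subgroups from the reduction modulo $p$ of a cover of curves is an idea taken from Raynaud's proof of Abhyankar's conjecture \cite{Ray}. Our parameter space is a partial compactification of a Hurwitz space in the sense of \cite{FV}. The Euler characteristic which gives Theorem~\ref{homology}~(ii) was studied by Hawkes and Isaacs \cite{HI}.

Theorem~\ref{homology} and Corollary~\ref{qc} are proved in Section~\ref{sec:hom}. To deduce Theorem~\ref{main} it remains to show that the fundamental group is abelian in a minimal counterexample. This is done in Section~\ref{sec:main}. The classification enters there, and only through Lemma~\ref{simple}. We do not know how to remove it from that step.

Our group theoretic notation, and the basic facts about coprime action, are as in \cite{FGT}. We do not distinguish between a simplicial complex and its realization. A space is $(-1)$-connected if it is non-empty, and every space is $k$-connected for $k\le-2$. Varieties are reduced but may be reducible. For non-archimedean analytic spaces we follow \cite{B1}.

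\section{Proof of Theorem~\ref{homology}}\label{sec:hom}

Until the end of the proof of Theorem~\ref{homology}~(i) we assume the following.

\begin{hyp}\label{hyp}
$G=K\rtimes A$, where $K$ is a finite $p'$-group and $A$ is an elementary abelian $p$-group of rank $r\ge2$.
\end{hyp}

Set $\Delta=\Delta(G)$ and let $g\mapsto\bar g$ be the projection of $G$ onto $A$. It is injective on $p$-subgroups, so these are all elementary abelian and $\Delta$ has dimension $r-1$.

Call a subset of $G$ \emph{independent} if its elements have distinct, linearly independent images in $A$. For $H\le G$, let $\I(H)$ be the simplicial complex of independent subsets of $H$, and put $\I=\I(G)$. Then $\I(H)$ is the independence complex of a matroid of rank $m(\overline H)$. Hence it is $(m(\overline H)-2)$-connected \cite{Bj}.

\begin{lemma}\label{phi}
There is a continuous map $\varphi:\Delta\to\I$ such that $\varphi(\Delta(S))\subseteq\I(S)$ for every $S\in\Syl_p(G)$.
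\end{lemma}

\begin{proof}
We define $\varphi$ one skeleton at a time so that each simplex $E_0<\dots<E_i$ is mapped into $\I(E_i)$. By induction its boundary has already been mapped into $\I(E_i)$. As $m(E_i)\ge i+1$, this complex is $(i-1)$-connected, and so the map extends over the simplex.
\end{proof}

Our aim is to prove that $\varphi$ induces a surjection in cohomology. We first construct the family of covers.

Let $z_1,\dots,z_n$ be the elements of $G\setminus K$. Let $\T$ be the complex affine space with coordinates $e_1,\dots,e_n$ subject to $e_1+\dots+e_n=1$, and put
$$t_j=e_1+\dots+e_j\qquad(0\le j\le n).$$
Thus $t_0=0$ and $t_n=1$. Let $\Sigma\subset\T(\C)$ be the simplex on which all $e_j$ are real and non-negative, and let $\Sigma^\circ$ be its interior. Identifying $z_j$ with the $j$th vertex of $\Sigma$, we regard $\I$ as a union of faces of $\Sigma$.

For $e\in\T(\C)$ put $U_e=\PP(\C)\setminus\{t_0,\dots,t_n\}$. A \emph{framed cover} of $U_e$ is a principal $G$-covering, not necessarily connected, with a chosen point above $\infty$. Framed covers have no non-trivial automorphisms, and they correspond to homomorphisms $\pi_1(U_e,\infty)\to G$. The image of the homomorphism is the stabilizer of the component which contains the chosen point. We call it the \emph{monodromy group}.

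For $e\in\Sigma$, the group $\pi_1(U_e,\infty)$ is free, with one generator for each $j$ such that $e_j>0$. This generator is a loop which meets $[0,1]$ just once, crossing the interval $(t_{j-1},t_j)$ upwards. Let $\rho_e$ be the homomorphism which sends it to $z_j$. The monodromy group of $\rho_e$ is $\langle z_j\mid e_j>0\rangle$.

\begin{lemma}\label{family}
There is an irreducible normal variety $W$, with a finite morphism $W\to\T$, such that the following exist for
$$U=\{(w,x)\in W\times\PP\mid x\ne t_j(w)\text{ for }0\le j\le n\}.$$
\begin{enumerate}
\item A finite \'etale principal $G$-cover $Y\to U$ with a section over $W\times\{\infty\}$, which we call the framing.
\item A continuous section $s:\Sigma\to W(\C)$ of $W\to\T$ such that, for all $e\in\Sigma$, the framed cover above $s(e)$ corresponds to $\rho_e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\T^\circ\subset\T$ be the open set where the $t_j$ are pairwise distinct. Over $\T^\circ(\C)$ the spaces $U_e$ form a fibre bundle with the section $\infty$. So the sets $\Hom(\pi_1(U_e,\infty),G)$ form a finite covering space of $\T^\circ(\C)$, and $e\mapsto\rho_e$ is a continuous section $s$ of it over $\Sigma^\circ$. Let $W^\circ$ be the connected component which contains $s(\Sigma^\circ)$. By the Riemann existence theorem \cite[XII, Th\'eor\`eme 5.1]{SGA1}, $W^\circ$ is a variety which is finite and \'etale over $\T^\circ$. Define $W$ to be the normalization of $\T$ in $W^\circ$.

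Since framed covers have no automorphisms, those parametrized by $W^\circ$ fit together to form a principal $G$-covering of the part of $U(\C)$ above $W^\circ$, with a section along $\infty$. We extend it to $U(\C)$. Given $(w,x)\in U(\C)$, choose an open topological disc $\Omega\subset\PP(\C)$ which contains $x$ and $\infty$ and whose closure contains no $t_j(w)$. For a small neighbourhood $W'$ of $w$ we have $W'\times\Omega\subseteq U(\C)$. Over $(W'\cap W^\circ)\times\Omega$ the covering has a unique trivialization which extends the framing. Use it to extend the covering trivially over $W'\times\Omega$. As $U$ is normal, removing a nowhere dense analytic subset does not disconnect a connected open subset of $U(\C)$. Hence the transition functions extend, and the local extensions glue. A second application of the Riemann existence theorem gives (i).

The map $W(\C)\to\T(\C)$ is proper with finite fibres, and each point of $\Sigma$ has arbitrarily small neighbourhoods which meet $\Sigma^\circ$ in a connected set. Therefore $s$ extends continuously to $\Sigma$. The monodromy along a fixed loop in $\PP(\C)$ is a locally constant function of $w$, on the open set where the loop avoids all $t_j(w)$. Applying this to the generators of $\pi_1(U_e,\infty)$ and approaching $e$ from $\Sigma^\circ$ gives (ii).
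\end{proof}

For $H\le G$, let $W_H$ be the set of $w\in W(\C)$ such that the monodromy group of the framed cover above $w$ is contained in $H$.

\begin{lemma}\label{facts}
The following hold.
\begin{enumerate}
\item $W_H$ is Zariski closed. Above $W_H$, the cover $Y$ contains an algebraic principal $H$-subcover through the framing.
\item Let $\chi\in\Hom(A,\Z/p)$ and let $n_j$ be an integer representing $\chi(\bar z_j)$. The cover of $U$ with group $\Z/p$ obtained from $Y/K$ by means of $\chi$ is
$$y^p=\prod_{j=1}^n\Bigl(1+\frac{e_j}{x-t_j}\Bigr)^{n_j}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Since the monodromy along a fixed loop is locally constant, $W_H$ is closed in the complex topology. Partition $W$ into finitely many locally closed subvarieties according to which of the $t_j$ coincide. Over each of them $U$ is a fibre bundle, and so the monodromy group is locally constant. Thus $W_H$ is also constructible, and therefore it is Zariski closed. For $w\in W_H$, take the $H$-translates of the component of $Y_w$ through the framing. In each trivialization over $W'\times\Omega$ from the proof of Lemma~\ref{family}, these are just the sheets indexed by $H$. So together they form an open and closed subset of the part of $Y(\C)$ above $W_H$. This proves (i).

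The $j$th bracket in (ii) is $(x-t_{j-1})/(x-t_j)$, which is a unit on $U$. Hence the equation defines a finite \'etale cover of $U$, which we frame by $y=1$. Above $s(e)$ with $e\in\Sigma^\circ$, the $j$th bracket is a negative real number exactly on $(t_{j-1},t_j)$. On continuing a $p$th root of it around the $j$th generator, the root is multiplied by a primitive $p$th root of unity which does not depend on $j$. Around the other generators it is unchanged. So the two framed covers in (ii) agree above $s(e)$. They therefore agree above the connected variety $W^\circ$ and, as $U$ is normal, on all of $U$.
\end{proof}

Let $V$ be the closed subvariety of $W$ on which the set $\{z_j\mid e_j\ne0\}$ is independent. For $S\in\Syl_p(G)$ put $V_S=V\cap W_S$. By Lemma~\ref{family}~(ii),
\begin{equation}\label{real}
s(\I)\subseteq V(\C)\quad\text{and}\quad s(\I(S))\subseteq V_S(\C).
\end{equation}

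We now fix an isomorphism of fields $\C\cong\C_p$, and from here on $|\cdot|$ is the resulting $p$-adic absolute value. A complex variety $X$ then has both its usual space of points $X(\C)$ and a Berkovich space $X^\an$. Let $\zeta$ be a primitive $p$th root of unity and put $\lambda=\zeta-1$, so that $0<|\lambda|<1$. For $v\in V^\an$, with completed residue field $\mathcal H(v)$, define
$$R(v)=\max_j|e_j(v)|\quad\text{and}\quad D_v=\{x\mid |x|\ge R(v)|\lambda|^{-p}\}\subset(\PP_{\mathcal H(v)})^\an.$$
We have $R(v)\ge1$ and $|t_j(v)|\le R(v)$ for all $j$. So $D_v$ is a closed disc about $\infty$ which contains no $t_j(v)$, and $Y$ restricts to a finite \'etale cover of $D_v$. Define $P(v)\le G$ to be the stabilizer of the connected component of this cover through the framing. The framing is a rational point, so this component is geometrically connected and $P(v)$ does not change when $\mathcal H(v)$ is enlarged.

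The next lemma is the point at which we use the independence of the $z_j$ and the fact that $K$ is a $p'$-group.

\begin{lemma}\label{key}
For every $v\in V^\an$, $P(v)$ is a non-trivial $p$-group.
\end{lemma}

\begin{proof}
We work over the completion $k$ of an algebraic closure of $\mathcal H(v)$, with valuation ring $\mathcal O$. Let $J=\{j\mid e_j(v)\ne0\}$. The $\bar z_j$ with $j\in J$ form part of a basis of $A$. Apply Lemma~\ref{facts}~(ii) to the dual basis. It shows that, above $v$, the cover $Y/K$ is a disjoint union of copies of the cover $X$ defined by
$$y_j^p=1+\frac{e_j}{x-t_j}\qquad(j\in J).$$
Choose $l\in J$ with $|e_l|=R(v)$. The coordinate $\xi=e_l/(\lambda^px)$ identifies $D_v$ with the closed unit disc. Substituting $y_j=1+\lambda u_j$, the equations become
$$\frac{(1+\lambda u_j)^p-1}{\lambda^p}=\frac{e_j}{e_l}\cdot\frac{\xi}{1-(t_j/e_l)\lambda^p\xi}\qquad(j\in J).$$
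The left side is a monic polynomial in $u_j$ with roots $(\zeta^i-1)/\lambda$, for $0\le i<p$. These roots are integral and reduce to the elements $i$ of the prime field. The right side lies in $\mathcal O\langle\xi\rangle$. Hence the equations define a finite \'etale $\mathcal O\langle\xi\rangle$-algebra whose reduction is given by
$$u_j^p-u_j=c_j\xi\qquad(j\in J),$$
where $c_j$ is the residue of $e_j/e_l$.

These last equations are additive. They define a smooth one-dimensional closed subgroup of a vector group over the residue field, and each connected component of such a group is an affine line. A smooth affine formal scheme over $\mathcal O$ whose special fibre is an affine line has a closed disc as its generic fibre. Thus every component of $X$ above $D_v$, and so every component of $Y/K$ above $D_v$, is a closed disc.

A finite \'etale Galois cover of a closed disc over $k$ whose degree is prime to $p$ is trivial \cite[Theorem 6.3.2]{B1}. So $Y\to Y/K$ splits above $D_v$, which means that $P(v)\cap K=1$. Hence $P(v)$ is a $p$-group. Finally $c_l=1$ and the curve $u_l^p-u_l=\xi$ is connected. So $X$ has no section over $D_v$, and $P(v)\ne1$.
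\end{proof}

For $S\in\Syl_p(G)$ put $Z_S=\{v\in V^\an\mid P(v)\le S\}$.

\begin{lemma}\label{open}
$Z_S$ is open in $V^\an$ and contains $V_S^\an$.
\end{lemma}

\begin{proof}
We have $P(v)\le S$ if and only if $Y/S$ has a section over $D_v$ which extends the framing. So $V_S^\an\subseteq Z_S$ by Lemma~\ref{facts}~(i).

Since $R$ is continuous, the union of the discs $D_v$ is closed in $(V\times\PP)^\an$. It is therefore proper over $V^\an$. Suppose that $v\in Z_S$, and let $\sigma$ be the section of $Y/S$ over $D_v$. A section of a finite \'etale cover over the completed residue field at a point extends uniquely to a germ of a section at that point \cite[Theorem 3.4.1]{B1}. Thus $\sigma$ is a section, over the compact set $D_v$, of the sheaf of local sections of $Y/S$. Consequently it extends to an open neighbourhood of $D_v$ in $(V\times\PP)^\an$. By properness this neighbourhood contains $D_{v'}$ for all $v'$ near $v$. The extension agrees with the framing at $(v,\infty)$, and hence at $(v',\infty)$ for all $v'$ near $v$. Therefore $Z_S$ contains a neighbourhood of $v$.
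\end{proof}

It remains to carry this information back to the complex topology. Fix a prime $q$, possibly equal to $p$. Cohomology now means sheaf cohomology with coefficients in $\F_q$.

Let $\N$ be the simplicial complex whose simplices are the sets of Sylow $p$-subgroups of $G$ with non-trivial intersection. A covering $(X_S)_{S\in\Syl_p(G)}$ of a topological space $X$ will be called \emph{adapted} if its members are all open or all closed, and $\bigcap_{S\in\tau}X_S=\emptyset$ whenever $\tau$ is not a simplex of $\N$. In either case the \v Cech complex of sheaves $\mathcal C^\bullet$ of the covering is a resolution of the constant sheaf \cite[II, Th\'eor\`eme 5.2.1]{God}. Constant sections give a map from the cochain complex of $\N$ to $\Gamma(X,\mathcal C^\bullet)$, and so a homomorphism
$$\nu_X:H^*(\N)\to H^*(X).$$
Suppose that $X$ and $X'$ have adapted coverings, of either kind, and that $f:X\to X'$ is continuous with $f(X_S)\subseteq X'_S$ for all $S$. Then $f$ induces a map between the resolutions, and so
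\begin{equation}\label{nat}
f^*\circ\nu_{X'}=\nu_X.
\end{equation}

For a complex variety $X$, let $c_X$ be the composite
$$H^*(X^\an)\to H^*_\et(X^\an)\cong H^*_\et(X)\cong H^*(X(\C)).$$
Here the first group is the cohomology of the topological space underlying $X^\an$. The first isomorphism is Berkovich's comparison theorem \cite{B2}, which applies to all finite coefficients because the ground field has characteristic $0$. The second is Artin's comparison theorem \cite[XVI, \S4]{SGA4}. The map $c_X$ is natural in $X$.

\begin{lemma}\label{compare}
If $X$ is a complex variety with an adapted covering by closed subvarieties, then $c_X\circ\nu_{X^\an}=\nu_{X(\C)}$.
\end{lemma}

\begin{proof}
Let $X_{\mathrm{Zar}}$ be the Zariski space of $X$, and let $\alpha\in H^*(\N)$. By \eqref{nat}, both $\nu_{X^\an}(\alpha)$ and $\nu_{X(\C)}(\alpha)$ are pulled back from $\nu_{X_{\mathrm{Zar}}}(\alpha)$. The maps which make up $c_X$ are induced by morphisms of topoi over $X_{\mathrm{Zar}}$. So $c_X$ takes the first pull-back to the second.
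\end{proof}

\begin{proof}[Proof of Theorem~\ref{homology}~(i)]
The case $r=1$ is trivial, so assume Hypothesis~\ref{hyp}. The subcomplexes $\Delta(S)$ form an adapted covering of $\Delta$. For a simplex $\tau$ of $\N$, their intersection over $S\in\tau$ is $\Delta(\bigcap\tau)$, which is a cone. Hence $\nu_\Delta$ is an isomorphism.

By Lemmas~\ref{key} and~\ref{open}, the sets $Z_S$ form an adapted open covering of $V^\an$. As $V_S^\an\subseteq Z_S$, the $V_S$ form an adapted closed covering of their union $V_0$.

Let $\alpha\in H^i(\N)$ and put
$$\beta=c_V(\nu_{V^\an}(\alpha))\in H^i(V(\C)).$$
By \eqref{nat}, the restriction of $\nu_{V^\an}(\alpha)$ to $V_0^\an$ is $\nu_{V_0^\an}(\alpha)$. So the naturality of $c$ and Lemma~\ref{compare} show that the restriction of $\beta$ to $V_0(\C)$ is $\nu_{V_0(\C)}(\alpha)$. By Lemma~\ref{phi} and \eqref{real}, $s\circ\varphi$ maps each $\Delta(S)$ into $V_S(\C)$. Using \eqref{nat} again, we obtain
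$$\varphi^*(s^*\beta)=\nu_\Delta(\alpha),\qquad\text{where } s^*\beta\in H^i(\I).$$
Therefore $\varphi^*:H^i(\I)\to H^i(\Delta)$ is surjective for all $i$. Since $\I$ is $(r-2)$-connected, $\widetilde H^i(\Delta;\F_q)=0$ for $i\le r-2$. This holds for every prime $q$, and $\Delta$ is a finite complex of dimension $r-1$. The result follows from the universal coefficient theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{homology}~(ii)]
Put $\Delta=\Delta(K\rtimes A)$. Its top homology group is free abelian, and by (i) it has rank $(-1)^{r-1}\tilde\chi(\Delta)$. If $C_A(K)\ne1$, then $\Delta$ is contractible \cite[Proposition 2.4]{Q}. So assume that $A$ acts faithfully.

For a hyperplane $H$ of $A$ put $m_H=|C_K(H):C_K(A)|$. Wielandt's fixed point formula \cite{W} says that $|C_K(B):C_K(A)|=\prod_{H\ge B}m_H$ for all $B\le A$. Hence $B$ has $|K:C_K(B)|=\prod_{H\not\ge B}m_H$ conjugates. Every $p$-subgroup of $K\rtimes A$ is conjugate to exactly one subgroup of $A$. So, if $\mu$ is the M\"obius function of the subgroup lattice of $A$, then
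$$-\tilde\chi(\Delta)=\sum_{B\le A}\mu(1,B)\prod_{H\not\ge B}m_H=\sum_{\mathcal X}\mu_{\mathcal X}\prod_{H\in\mathcal X}(m_H-1).$$
Here $\mathcal X$ runs over all sets of hyperplanes, and $\mu_{\mathcal X}$ is the sum of $\mu(1,B)$ over those $B$ which lie in no member of $\mathcal X$. By inclusion and exclusion,
$$\mu_{\mathcal X}=\sum_{\mathcal Y\subseteq\mathcal X,\ \bigcap\mathcal Y=1}(-1)^{|\mathcal Y|}.$$
This is zero if $\bigcap\mathcal X\ne1$. Otherwise it is the M\"obius number of the lattice of intersections of members of $\mathcal X$. That lattice is geometric of rank $r$, and so $(-1)^r\mu_{\mathcal X}>0$ \cite{Rota}. The rank of the top homology group is therefore
$$\sum_{\bigcap\mathcal X=1}|\mu_{\mathcal X}|\prod_{H\in\mathcal X}(m_H-1).$$
Take $\mathcal X=\{H\mid m_H>1\}$ and $B=\bigcap\mathcal X$. Then $|K:C_K(B)|=1$, so $B=1$. This $\mathcal X$ makes a positive contribution to the sum, which proves (ii).
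\end{proof}

\begin{proof}[Proof of Corollary~\ref{qc}]
Let $K=O_{p'}(G)$ and let $A\le G$ be elementary abelian of rank $r$. Since $G$ is $p$-soluble and $O_p(G)=1$, the Hall--Higman lemma gives $C_G(K)\le K$. So $A$ acts faithfully on $K$, and $\Delta(KA)$ carries a non-zero reduced $(r-1)$-cycle by Theorem~\ref{homology}. As $\Delta(G)$ has dimension $r-1$, this cycle is not a boundary in $\Delta(G)$.
\end{proof}

\section{The proof of Theorem~\ref{main}}\label{sec:main}

We begin with the only fact about the known simple groups that we need.

\begin{lemma}\label{simple}
Suppose that $L$ is a non-abelian simple $p'$-group and that $B$ is an elementary abelian $p$-subgroup of $\Aut(L)$. Then $|B|\le p$. Furthermore, there is a $B$-invariant subgroup $T\ne1$ of $L$ such that $L$ is generated by its proper $B$-invariant subgroups which contain $T$.
\end{lemma}

\begin{proof}
Suppose that $B=1$. Let $T=\langle t\rangle$, where $t$ is an involution of $L$. The subgroups $\langle t,t'\rangle$, with $t'$ an involution, are soluble and generate $L$.

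Suppose that $B\ne1$. By the classification and \cite[Theorem 7.1.2]{GLS}, $L$ is a group of Lie type and $B$ is generated by a field automorphism of order $p$. So $B$ normalizes two opposite maximal unipotent subgroups $Q$ and $Q^-$, which together generate $L$, and $T=C_Q(B)\ne1$. As $Q$ and $Q^-$ are $B$-invariant Sylow subgroups, they are conjugate under $C_L(B)$. Hence $L=\langle Q,C_L(B)\rangle$, and both $Q$ and $C_L(B)$ are proper and contain $T$.
\end{proof}

For the next three lemmas we assume the following.

\begin{hyp}\label{min}
$G=K\rtimes A$ is a counterexample to Theorem~\ref{main} of least order, and $\Delta=\Delta(G)$.
\end{hyp}

\begin{lemma}\label{reduce}
The following hold.
\begin{enumerate}
\item $r\ge3$, and $\pi_1(\Delta)$ is a non-trivial perfect group.
\item $A$ acts faithfully on $K$, and $K$ is a direct product of non-abelian simple groups which are permuted transitively by $A$.
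\end{enumerate}
\end{lemma}

\begin{proof}
For $1\ne E\le A$ we have $\Delta_{>E}\cong\Delta(C_K(E)\rtimes A/E)$. This is spherical of dimension $r-m(E)-1$, by the minimality of $G$. The open intervals below and between vertices of $\Delta$ are posets of proper non-zero subspaces of a vector space, and are spherical by the Solomon--Tits theorem. Links in $\Delta$ are joins of such complexes, so they are all spherical of the correct dimension. Hence $\Delta$ itself is not $(r-1)$-spherical. Now (i) follows from Theorem~\ref{homology} and the Hurewicz theorem.

As $\Delta$ is not contractible, $C_A(K)=1$ by \cite[Proposition 2.4]{Q}. Suppose that $N$ is normal in $G$ and $1<N<K$. By minimality $\Delta(G/N)$ is Cohen--Macaulay. The preimage in $\Delta$ of the subcomplex on the subgroups of a vertex $E$ of $\Delta(G/N)$ is $\Delta(N_E)$. By minimality again, this is Cohen--Macaulay of dimension $m(E)-1$. So $\Delta$ is Cohen--Macaulay by Quillen's fibre theorem \cite[Corollary 9.7]{Q}, a contradiction. Thus $K$ is a minimal normal subgroup of $G$. It is not abelian, by \cite[Theorem 11.2]{Q}. This gives (ii).
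\end{proof}

Let $L$ be a simple factor of $K$ and put $B=N_A(L)$. Since $A$ is abelian and transitive on the factors, $B$ acts faithfully on $L$. So $|B|\le p$ by Lemma~\ref{simple}. Write $A=B\times A_0$, and use additive notation for $A_0$, which has rank at least $2$. We identify $K$ with the group $L^{A_0}$ of functions from $A_0$ to $L$, where $A_0$ acts by translation and $B$ acts on the values. Fix $T$ as in Lemma~\ref{simple}, and let $\mathcal M$ be the set of proper $B$-invariant subgroups of $L$ which contain $T$.

Let $\widehat K$ be the universal completion of the amalgam formed by the subgroups $C_K(E)$, $1\ne E\le A$. We regard each $C_K(E)$ as a subgroup of $\widehat K$. The group $A$ acts on $\widehat K$, and there is a natural $A$-equivariant surjection $\widehat K\to K$. Denote its kernel by $\Pi$. The contractible complex $\Delta(A)$ is a strict fundamental domain for the action of $K$ on $\Delta$, and the stabilizer of its vertex $E$ is $C_K(E)$. Hence
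\begin{equation}\label{pi}
\Pi\cong\pi_1(\Delta);
\end{equation}
see \cite[Chapter II.12]{BH}.

For $M\in\mathcal M$, the subgroup $M^{A_0}$ of $K$ is proper and $A$-invariant. By the minimality of $G$, and the analogue of \eqref{pi} for this subgroup, $M^{A_0}$ is the universal completion of its own amalgam of centralizers. So there is a unique homomorphism
$$\iota_M:M^{A_0}\to\widehat K$$
which agrees with the inclusion on each $C_{M^{A_0}}(E)$. By uniqueness, $\iota_M$ is $A$-equivariant and restricts to $\iota_T$ on $T^{A_0}$. For $t\in T$, let $\hat t$ be the image under $\iota_T$ of the function which has the value $t$ at $0$ and is trivial elsewhere.

Let $a\in A\setminus B$, with projection $a_0\ne0$ in $A_0$. The orbits of $\langle a\rangle$ on $A_0$ are the lines parallel to $a_0$. For such a line $\ell$, let $L(a,\ell)$ be the group of functions which are fixed by $a$ and supported on $\ell$. Evaluation at any point of $\ell$ is an isomorphism $L(a,\ell)\to L$, and
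$$C_K(a)=\prod_\ell L(a,\ell).$$
If $B\ne1$, then the non-cyclic group $A/B$ acts coprimely on $C_K(B)$, and so $C_K(B)$ is generated by the subgroups $C_K(\langle B,a\rangle)$ with $a\notin B$. Hence in all cases the groups $L(a,\ell)$ generate $\widehat K$.

For $g\in L$, let $x_a(g)$ be the element of $L(a,\langle a_0\rangle)$ which has the value $g$ at $0$. Let $Q_a$ be the product of those $L(a,\ell)$ with $0\notin\ell$. We view these in $\widehat K$, where $x_a(g)$ centralizes $Q_a$.

\begin{lemma}\label{conj}
Suppose that $t\in T$ and $g\in L$. Then
\begin{enumerate}
\item $\hat t$ centralizes $Q_a$ for all $a\in A\setminus B$; and
\item $\hat t^{\,x_a(g)}$ does not depend on the choice of $a\in A\setminus B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $0\notin\ell$. For $M\in\mathcal M$, evaluation maps $L(a,\ell)\cap M^{A_0}$ onto $M$. Since $\mathcal M$ generates $L$, these subgroups generate $L(a,\ell)$. Each of them commutes, inside $M^{A_0}$, with the functions supported at $0$. Applying $\iota_M$ gives (i).

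Let $a,b\in A\setminus B$, and suppose first that $a_0$ and $b_0$ are linearly independent. Then $E=\langle a,b\rangle$ acts regularly on the plane which they span. So there is $f\in C_K(E)$ which is supported on this plane and has $f(0)=g$. In $\widehat K$, the element $f$ lies in both $Q_ax_a(g)$ and $Q_bx_b(g)$. By (i),
$$\hat t^{\,x_a(g)}=\hat t^{\,f}=\hat t^{\,x_b(g)}.$$
If $\langle a_0\rangle=\langle b_0\rangle$, we compare both $a$ and $b$ with an element of $A_0\setminus\langle a_0\rangle$. This proves (ii).
\end{proof}

\begin{lemma}\label{central}
$\Pi\le Z(\widehat K)$.
\end{lemma}

\begin{proof}
Fix $t\in T$, and write $y(g)$ for the element in Lemma~\ref{conj}~(ii). Let $a\in A\setminus B$. Both $\hat t$ and $x_a(g)$ centralize $Q_a$, and so $y(g)$ does too. Also $y(g)^{x_a(h)}=y(gh)$ for all $h\in L$.

Let $\varepsilon:\widehat K\to L$ be the natural map to $K$ followed by evaluation at $0$. We have just shown that
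$$y(g)^k=y(g\,\varepsilon(k))\qquad\text{for all }g\in L$$
whenever $k$ lies in one of the groups $L(a,\ell)$. These groups generate $\widehat K$, so the formula holds for all $k\in\widehat K$. In particular, $\Pi$ centralizes $y(1)=\hat t$.

Now $C=C_{\widehat K}(\Pi)$ is an $A$-invariant normal subgroup of $\widehat K$ which contains $\hat t$ for all $t\in T$. Hence it contains $\iota_T(T^{A_0})$. As $T\ne1$, it follows that $C$ meets every $L(a,\ell)$ non-trivially. These groups are simple, so they all lie in $C$. Thus $C=\widehat K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If the theorem is false, we may assume Hypothesis~\ref{min}. By \eqref{pi} and Lemma~\ref{central}, $\pi_1(\Delta)$ is abelian. This contradicts Lemma~\ref{reduce}~(i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{general}]
Let $f$ be the natural map from the poset underlying $\Delta(G)$ to the one underlying $\Delta(G/N)$. It is strictly increasing. The preimage of the set of subgroups of a vertex $E$ spans $\Delta(N_E)$, and $N_E$ is a split extension of $N$ by $E$. By Theorem~\ref{main}, $\Delta(N_E)$ is Cohen--Macaulay of dimension $m(E)-1$. So (iii) follows from \cite[Corollary 9.7]{Q}.

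The preimage of the set of proper subgroups of $E$ spans a complex of dimension $m(E)-2$, while $\Delta(N_E)$ is $(m(E)-2)$-connected. This is the hypothesis of the poset fibre theorem \cite[Theorem 1.1]{BWW}, whose conclusion is the decomposition in (i). Finally, the join of an $(m(E)-2)$-connected complex with a $(k-m(E))$-connected complex is $k$-connected. Hence (ii) follows from (i).
\end{proof}

\begin{thebibliography}{99}

\bibitem{SGA4} M. Artin, A. Grothendieck and J.-L. Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas (SGA 4), Tome 3}, Lecture Notes in Math. 305, Springer, 1973.

\bibitem{FGT} M. Aschbacher, \emph{Finite group theory}, second edition, Cambridge University Press, 2000.

\bibitem{A} M. Aschbacher, Simple connectivity of $p$-group complexes, \emph{Israel J. Math.} 82 (1993), 1--43.

\bibitem{AS} M. Aschbacher and S. D. Smith, On Quillen's conjecture for the $p$-groups complex, \emph{Ann. of Math.} 137 (1993), 473--529.

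\bibitem{B1} V. G. Berkovich, \'Etale cohomology for non-Archimedean analytic spaces, \emph{Publ. Math. IH\'ES} 78 (1993), 5--161.

\bibitem{B2} V. G. Berkovich, On the comparison theorem for \'etale cohomology of non-Archimedean analytic spaces, \emph{Israel J. Math.} 92 (1995), 45--59.

\bibitem{Bj} A. Bj\"orner, The homology and shellability of matroids and geometric lattices, in \emph{Matroid applications}, Cambridge University Press, 1992, 226--283.

\bibitem{BWW} A. Bj\"orner, M. L. Wachs and V. Welker, Poset fiber theorems, \emph{Trans. Amer. Math. Soc.} 357 (2005), 1877--1899.

\bibitem{BH} M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{DR} A. D\'\i az Ramos, On Quillen's conjecture for $p$-solvable groups, \emph{J. Algebra} 513 (2018), 246--264.

\bibitem{FV} M. D. Fried and H. V\"olklein, The inverse Galois problem and rational points on moduli spaces, \emph{Math. Ann.} 290 (1991), 771--800.

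\bibitem{God} R. Godement, \emph{Topologie alg\'ebrique et th\'eorie des faisceaux}, Hermann, 1958.

\bibitem{GLS} D. Gorenstein, R. Lyons and R. Solomon, \emph{The classification of the finite simple groups, Number 3}, American Mathematical Society, 1998.

\bibitem{SGA1} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem{HI} T. Hawkes and I. M. Isaacs, On the poset of $p$-subgroups of a $p$-solvable group, \emph{J. London Math. Soc.} 38 (1988), 77--86.

\bibitem{MP} E. G. Minian and K. I. Piterman, The fundamental group of the $p$-subgroup complex, arXiv:1903.03549.

\bibitem{OAI} OpenAI, Rational homology and Quillen's conjecture, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{PS} C. Parker and G. Stroth, An improved $3$-local characterisation of $\mathrm{McL}$ and its automorphism group, arXiv preprint, 2012.

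\bibitem{PW} J. Pulkus and V. Welker, On the homotopy type of the $p$-subgroup complex for finite solvable groups, \emph{J. Austral. Math. Soc. Ser. A} 69 (2000), 212--228.

\bibitem{Q} D. Quillen, Homotopy properties of the poset of nontrivial $p$-subgroups of a group, \emph{Adv. Math.} 28 (1978), 101--128.

\bibitem{Ray} M. Raynaud, Rev\^etements de la droite affine en caract\'eristique $p>0$ et conjecture d'Abhyankar, \emph{Invent. Math.} 116 (1994), 425--462.

\bibitem{Rota} G.-C. Rota, On the foundations of combinatorial theory I. Theory of M\"obius functions, \emph{Z. Wahrscheinlichkeitstheorie} 2 (1964), 340--368.

\bibitem{Seg} Y. Segev, Simply connected coset complexes for rank $1$ groups of Lie type, \emph{Math. Z.} 217 (1994), 199--214.

\bibitem{W} H. Wielandt, Beziehungen zwischen den Fixpunktzahlen von Automorphismengruppen einer endlichen Gruppe, \emph{Math. Z.} 73 (1960), 146--158.

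\end{thebibliography}

\end{document}
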